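\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm,algpseudocode}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator*{\E}{\mathbf{E}}
\DeclareMathOperator{\poly}{poly}

\title{Sample-Optimal Sparse Fourier Transform at Every Sparsity;\\
Nearly Linear Time and \textsc{SNR}-Free Sampling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
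We show that $O((k/\epsilon)\log(n/k))$ nonadaptive samples suffice to approximate the Fourier transform of an arbitrary length $n$ signal within a factor $1+\epsilon$ of its best $k$-term $\ell_2$ error, in time $(k/\epsilon)\poly(\log n)$. This holds for all side lengths in every fixed dimension, and for prime side lengths in every dimension with constants independent of the dimension. The sample bound is optimal in $n$, $k$ and $\epsilon$. It does not depend on the signal-to-noise ratio or on the additive precision, and the noise level need not be known. Previous worst-case algorithms take at least $k\log n$ samples. In place of a fixed filter, our algorithm fits a short filter to the samples themselves.
\end{abstract}

\section{Introduction}

A vector in $\CC^n$ can be approximated about as well as by its $k$ largest coordinates from $O(k\log(n/k))$ linear measurements \cite{ct06}. This number is optimal \cite{dipw10,pw11}, and if the measurements can be designed freely it is achievable with decoding time $k\poly(\log n)$ \cite{glps10}. In magnetic resonance imaging, spectroscopy and radio astronomy there is no such freedom, because the instrument measures Fourier coefficients. The basic question of the sparse Fourier transform is whether this restriction costs anything.

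The question has been attacked from two sides. One takes independent uniform samples and analyzes them through the Restricted Isometry Property (RIP) \cite{ct06,rv08,hr16,bik26}. The other takes structured samples and uses filters to hash frequencies into buckets \cite{hikp12,ikp14,ik14,k16,k17}. Nakos, Song and Wang \cite{nsw19} avoid both tools and use $O(k\log k\log n)$ samples and $\wt O(n)$ time in any dimension. They ask for robust sublinear algorithms that scale well with the dimension. For power-of-two side lengths, Cheraghchi and Lyu \cite{cl26} recently matched their sample bound in time $k^{7/2}\poly(\log n)$. In one dimension, Kapralov \cite{k17} achieves $O(k\log n)$ samples in time $k\poly(\log n)$, given the noise level and a polynomial bound on the signal-to-noise ratio (SNR).

All of these bounds are at least $k\log n$, so they read the whole signal once $k\ge n/\log n$. An image whose significant coefficients are a small constant fraction of the total falls in this range. For such a signal, a general linear sketch needs only a small constant fraction of $n$ measurements. The robust Fourier guarantees above save nothing.

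\paragraph{Our Contribution.}
We show that Fourier samples achieve the optimal $O(k\log(n/k))$ bound for every $k$, in time $k\poly(\log n)$. The result covers every fixed dimension with arbitrary side lengths, and every dimension with a prime side length. The samples are the same for every SNR, which removes from the sample complexity a dependence that \cite{nsw19} attributes to the techniques of the area. Even for small $k$ and polynomial SNR, we are not aware of an earlier published algorithm with optimal sample complexity and nearly linear time in any fixed dimension $d\ge2$, or for large prime side lengths in growing dimension.

\subsection{Preliminaries}

Let $G=\Z_{p_1}\times\cdots\times\Z_{p_d}$ and $n=|G|\ge2$. Write $\TT=\mathbb R/\Z$ and $e(\theta)=e^{2\pi\mathbf i\theta}$. For $f,t\in G$ let $\ip ft=\sum_jf_jt_j/p_j\in\TT$. Our guarantees are invariant under scaling, so we normalize the transform of $x\in\CC^G$ by
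\[
x_t=\sum_{f\in G}\wh x_f\,e(\ip ft).
\]
The tail $\wh x_{-k}$ is $\wh x$ with its $k$ largest coordinates replaced by zero. We consider two settings.
\begin{itemize}
\item \emph{Prime side length:} $G=\Z_p^d$, where $p$ is any prime and $d$ is arbitrary. Hidden constants are absolute.
\item \emph{Fixed dimension:} $p_1,\dots,p_d$ are arbitrary. Hidden constants, including exponents of logarithms, may depend on $d$.
\end{itemize}
Arithmetic on complex numbers, square roots and evaluation of roots of unity have unit cost.

\subsection{Our result}

\begin{theorem}[main result, informal version]\label{thm:informal}
In both settings, for every $k\le n$ and $\epsilon,\delta\in(0,1]$, there is an algorithm that reads $O((k/\epsilon)\log(2n/k))$ nonadaptive samples of any $x\in\CC^G$, runs in time $(k/\epsilon)\poly(\log(n/\delta))$, and outputs a $6k$-sparse vector $y$ such that, with probability at least $9/10$,
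\begin{equation}\label{eq:goal}
\|\wh x-y\|_2^2\le(1+\epsilon)\|\wh x_{-k}\|_2^2+\delta^2\|\wh x\|_2^2 .
\end{equation}
The distribution of the sample set does not depend on $\delta$.
\end{theorem}

Guarantee \eqref{eq:goal} is the $\ell_2/\ell_2$ guarantee in the form used by \cite{hikp12}, whose sample bound is larger by a factor $\log(n/\delta)$. Theorem~\ref{thm:lower} shows that $\min\{n,(k/\epsilon)\log(n/k)\}$ is the right order for nonadaptive algorithms with this output sparsity. Table~\ref{tbl} lists earlier results.

\begin{table}[t]
\centering\footnotesize
\begin{tabular}{|l|l|l|l|l|l|}
\hline
\textbf{Reference}&\textbf{Samples}&\textbf{Time}&\textbf{Universe}&\textbf{Needs}&\textbf{Guarantee}\\\hline
\cite{hikp12}&$k\log n\log(n/k)$&$k\log n\log(n/k)$&$\Z_{2^a}$&$R$&$\ell_2/\ell_2$\\\hline
\cite{ik14}&$k\log n$&$\wt O(n)$&$\Z_{2^a}^d$, fixed $d$&$\mu,R$&$\ell_\infty/\ell_2$\\\hline
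\cite{hr16}&$k\log^2k\log n$&$\wt O(n)$&any&&$\ell_2/\ell_1$\\\hline
\cite{k16}&$k\log n\log\log n$&$\wt O(k)$&$\Z_{2^a}^d$, fixed $d$&$\mu,R$&$\ell_2/\ell_2$\\\hline
\cite{k17}&$k\log n$&$\wt O(k)$&$\Z_{2^a}$&$\mu,R$&$\ell_2/\ell_2$\\\hline
\cite{azkk19}&$k\log n(\log\log n)^2$&$\poly(k\log n)$&$\Z_2^d$&&$\ell_2/\ell_2$\\\hline
\cite{nsw19}&$k\log k\log n$&$\wt O(n)$&any&$\mu,R$&$\ell_\infty/\ell_2$\\\hline
\cite{cl26}&$k\log k\log n$&$\wt O(k^{7/2})$&$\Z_{2^a}^d$&$\mu$&$\ell_\infty/\ell_2$\\\hline
Theorem~\ref{thm:informal}&$k\log(n/k)$&$\wt O(k)$&any, fixed $d$&&$\ell_2/\ell_2$\\\hline
Theorem~\ref{thm:informal}&$k\log(n/k)$&$\wt O(k)$&$\Z_p^d$, $p$ prime&&$\ell_2/\ell_2$\\\hline
\end{tabular}
\caption{Bounds for constant $\epsilon$ and precision $1/\poly(n)$; $\wt O$ hides $\poly(\log n)$. The entry $\mu$ marks a supplied noise level, and $R$ marks a bound stated for polynomial SNR. Cheraghchi and Lyu also give $\ell_2/\ell_2$ versions without $\mu$. The guarantee of \cite{hr16} holds for all signals at once.}\label{tbl}
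\end{table}

\paragraph{Comparison with $\ell_\infty/\ell_2$.}
Run Theorem~\ref{thm:informal} with $\epsilon=1$. The residual $c=\wh x-y$ now has the norm of the tail, up to a constant factor and the precision term. Averaging over $O(k)$ fresh uniform samples estimates any one $c_f$ with variance at most $\|c\|_2^2/(100k)$. A median of $O(\log n)$ repetitions, as in \cite{nsw19}, estimates all coordinates within $\|c\|_2/(2\sqrt k)$. So in our two settings the coordinatewise guarantee follows with $O(k\log n)$ samples, $\wt O(n)$ time and constant success probability.

\begin{remark}
We do not treat composite side lengths in unbounded dimension, such as $\Z_4^d$. Nearly linear time for those groups, the problem studied in \cite{kvz19,bkm23,cl26}, is not resolved here. We have not optimized constants or logarithmic factors in the running time.
\end{remark}

\subsection{Summary of previous filter-based techniques}

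Suppose $x$ is sampled along an arithmetic progression with a random step. Each frequency $f$ becomes a tone at a pseudorandom position $\theta_f$ on the circle, and a bandpass filter separates these tones into $O(k)$ buckets. A fixed filter that attenuates the other buckets by a factor $R$ has length about $k\log R$. This is the extra logarithm in \cite{hikp12}.

Later algorithms \cite{ikp14,ik14,k16,k17} use short filters that leak. They remove the leakage over many iterations, each of which reduces the SNR. The same samples must then work throughout an adaptive process, and the analyses use at least logarithmically many repetitions to ensure this. Exact aliasing filters do not leak, and they give fewer samples for random supports \cite{ghi13}. For worst-case supports they supply pairwise independent hashing only when $G$ has very many subgroups, as $\Z_2^d$ does.

\subsection{RIP-based algorithms: a quick overview}

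A near-isometry on sparse vectors makes the SNR irrelevant to the number of samples. However, independent samples cannot reach our bound. If $G$ has a subgroup of index $k$, every signal that is constant on its cosets is $k$-sparse, so the samples must meet all $k$ cosets. With independent uniform draws this takes $\Omega(k\log k)$ draws \cite{ct06}. The obstruction applies to any decoder for such samples, including that of \cite{nsw19}.

\subsection{Overview of our technique}

We describe the one-dimensional case with constant $\epsilon$. Our aim is to obtain the effect of leak-free buckets from progressions of length $O(k)$.

\subsubsection{Filters that exist but are never built}

Let $S$ be the set of the $k$ largest frequencies. To read off $f\in S$, a filter need not be tiny on a whole stopband. It need only vanish at the other $k-1$ tones of $S$, and decay enough to control the tail.

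\begin{lemma}[existence of filters, informal]
For most $f\in S$ there is a trigonometric polynomial of degree $O(k)$ that equals $1$ at $\theta_f$, vanishes at $\theta_g$ for all other $g\in S$, is bounded by $2$, and decays quickly away from $\theta_f$.
\end{lemma}

Most tones are well separated, and interpolation on those is well conditioned. The rest can form arbitrarily ill-conditioned clusters, but they span a space of small dimension, so most separated tones are far from that space. Each observation gives a bounded polynomial that vanishes on one part of $S$, and we multiply the two. Only a pairwise collision bound for the hashing is needed.

\subsubsection{Two filters must agree}

This filter depends on $S$, which is unknown. Arrange the samples along the progression in a Hankel matrix. Up to scaling it is
\[
Y=\sum_g\alpha_g\,v(\theta_g)v(\theta_g)^\top,
\]
where $v(\theta)$ is the unit vector of a pure tone. The filter is a vector $u_*$ of constant norm with $v^\top u_*=1$ and $Yu_*\approx\alpha_fv$, where $v=v(\theta_f)$.

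The algorithm searches, by convex optimization, for \emph{any} vector $u$ of constant norm with $v^\top u=1$ and $Yu\approx\alpha v$ for some $\alpha$. Since $Y$ is symmetric,
\[
\alpha_f\approx u^\top Yu_*=u_*^\top Yu\approx\alpha .
\]
The errors depend only on the tail, whatever the sizes of the other coefficients in $S$. The argument is deterministic, so it does not matter that $u$ was fitted to the samples. Applied to two shifted progressions, it also gives the phase by which $f$ turns under the shift, even when $\theta_f$ is known only roughly.

The programs we solve are versions of Capon's estimator \cite{capon69} with a norm constraint \cite{czo87}, and of the APES estimator \cite{ls96}. Comparing a fitted filter with an unknown ideal one through commutativity of convolution is an idea from adaptive denoising \cite{gn97,hjno15}, where convolutions of filters are also used. What we add is the existence of the filters above at length $O(k)$ for worst-case supports, and their use for hashing with only constant-factor losses.

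\subsubsection{$O(k\log(n/k))$ samples suffice}

A bucket contains about $n/k$ frequencies, so $O(\log(n/k))$ noisy phases identify its heavy frequency, by the multiway search of \cite{hikp12}. One round finds and estimates at least half of $S$. We subtract the estimates and halve $k$, following \cite{glps10}, and the sample counts decay geometrically.

For the running time, we write $Y$ in the Fourier basis. There $u_*$ is concentrated on polylogarithmically many coordinates near $\theta_f$. Each program can therefore be restricted to a small principal submatrix of $Y$, and polylogarithmically many FFTs produce all these submatrices. The precision $\delta$ affects the size of the submatrices and the accuracy of the computation, but not the samples.

\appendix
\section{Algorithm for Sample-Optimal Sparse Fourier Transform}

Section~\ref{sec:notation} defines the measurements, Section~\ref{sec:alg} gives the algorithm, and Section~\ref{sec:analysis} analyzes it.

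\subsection{Notations}\label{sec:notation}

Let $m=1$ for prime side length, and $m=d+1$ in fixed dimension. Hidden constants depend only on $m$. For $\theta\in\TT^m$, let $\|\theta\|$ be the largest distance of a coordinate from $\Z$. Let $\Lambda_A=\{0,\dots,A-1\}^m$. The symbol $\top$ denotes transposition without conjugation, and the norm of a matrix is its operator norm.

\begin{definition}[hashing]\label{def:hash}
For $1\le M\le n$, a hashing of order $M$ consists of a subgroup $H\le G$, a tuple $\sigma\in G^m$ and an integer $B$, chosen as follows.
\begin{itemize}
\item Prime side length. Let $r\le d-1$ be the largest integer with $p^r\le M$. Draw a uniformly random basis $b_1,\dots,b_d$ of $G$. Set $H=\mathrm{span}(b_1,\dots,b_r)$, $\sigma=b_{r+1}$ and $B=\lceil M/p^r\rceil\le p$.
\item Fixed dimension. Set $H=\{0\}$ and $B=\lceil M^{1/m}\rceil$. Draw $\sigma$ uniformly among the $m$-tuples that generate $G$.
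\end{itemize}
In both cases $M\le|H|B^m\le2^mM$. The \emph{class} $h(f)$ of a frequency $f$ is the restriction of $\ip f\cdot$ to $H$. Its \emph{position} is $\theta_f=(\ip f{\sigma_i})_{i\le m}\in\TT^m$. We measure closeness by
\[
\phi(\theta)=2^{-\lfloor\sqrt{B\|\theta\|}\rfloor},\qquad
\kappa(f,g)=\mathbf 1[h(f)=h(g)]\cdot\phi(\theta_f-\theta_g).
\]
\end{definition}

Put $A=6B$ and $\Gamma=(A^{-1}\Z/\Z)^m$. Define $v(\theta)\in\CC^\Gamma$ by
\[
v(\theta)_b=A^{-m}\sum_{s\in\Lambda_A}e(s\cdot(\theta-b)).
\]
This is the unitary DFT of $A^{-m/2}(e(s\cdot\theta))_{s\in\Lambda_A}$. Hence
\begin{equation}\label{eq:v}
\|v(\theta)\|_2=1,\qquad\|v(\theta)-v(\theta')\|_2\le2\pi mA\|\theta-\theta'\|,\qquad
w(\theta)=\sum_{b\in\Gamma}w(b)v(\theta)_b,
\end{equation}
where the last identity holds for every trigonometric polynomial $w$ with exponents in $\Lambda_A$.

Throughout, $y$ is the current approximation, $c=\wh x-y$ is the residual, and $\Xi=\|\wh x\|_1+\|y\|_1\ge\|c\|_1$. The parameter $\eta\in(0,1/2]$ is the working precision.

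\begin{definition}[measurement matrix]\label{def:Y}
For a hashing, a class $h$, a shift $a\in G$ and $s\in\Lambda_{2A}$, let
\[
X_{h,a}(s)=\sum_{g:\,h(g)=h}c_g\,e(\ip ga)\,e(s\cdot\theta_g).
\]
Let $Y_{h,a}\in\CC^{\Gamma\times\Gamma}$ be the symmetric matrix
\[
Y_{h,a}(b,b')=A^{-2m}\sum_{s,s'\in\Lambda_A}X_{h,a}(s+s')\,e(-s\cdot b-s'\cdot b').
\]
\end{definition}

Substituting the first formula in the second gives
\begin{equation}\label{eq:Y}
Y_{h,a}=\sum_{g:\,h(g)=h}c_g\,e(\ip ga)\,v(\theta_g)v(\theta_g)^\top .
\end{equation}
The contribution of $\wh x$ to $X_{h,a}(s)$ is $|H|^{-1}\sum_{t\in H}x_{a+s\cdot\sigma+t}\,e(-h(t))$. So one shift costs $|H|(2A)^m=O(M)$ samples for all classes together.

The contribution of $y$ is computed within $\eta\|y\|_1$ for each $s$ (Lemma~\ref{lem:time}). Let $\wt Y_{h,a}$ be the matrix formed from these computed values. It is exactly symmetric. Moreover $\wt Y_{h,a}-Y_{h,a}$ is obtained by unitary transformations from an $A^m\times A^m$ matrix with entries of modulus at most $A^{-m}\eta\Xi$. Therefore
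\begin{equation}\label{eq:pert}
\|\wt Y_{h,a}-Y_{h,a}\|\le\eta\Xi,\qquad\|\wt Y_{h,a}\|\le2\Xi .
\end{equation}

\begin{definition}[neighborhoods, admissible vectors and buckets]
Let $\Delta=C\log^2(n/\eta)$ for a large constant $C$, and let $N(\theta)=\{b\in\Gamma:\|b-\theta\|\le\Delta/B\}$. When a center $\theta$ is fixed, a bar denotes restriction to $N(\theta)$, and $\ov Y_{h,a}$ is the principal submatrix of $\wt Y_{h,a}$ on $N(\theta)$. The admissible vectors are
\[
\mathcal U(\theta)=\{u\in\CC^{N(\theta)}:\ov v(\theta)^\top u=1,\ \|u\|_2\le2K\},
\]
where $K$ is the constant of Lemma~\ref{lem:witness}. Let $Q\ge8\pi mK$ be a large integer constant. A \emph{bucket} is a pair $(h,\theta)$ of a class $h$ and a center $\theta\in((QA)^{-1}\Z/\Z)^m$. The bucket of $f$ has class $h(f)$ and a center nearest to $\theta_f$. There are $O(M)$ buckets.
\end{definition}

\subsection{Algorithm}\label{sec:alg}

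Algorithm~\ref{alg:prim} contains the two procedures that replace a filter. Each minimization there has the form $\min_{u\in\mathcal U(\theta)}\|Zu\|_2$, and we solve it to additive accuracy $\eta\|Z\|$. If $\mathcal U(\theta)$ is empty, \textsc{Estimate} returns $0$ and \textsc{Phase} returns $1$.

\begin{algorithm}[ht]
\caption{Reading one bucket}\label{alg:prim}
\begin{algorithmic}[1]
\Procedure{Estimate}{$f,a$}\Comment{The center is $\theta_f$}
\State Find $u\in\mathcal U(\theta_f)$ minimizing the distance from $\ov Y_{h(f),a}u$ to the line $\CC\,\ov v(\theta_f)$
\State Let $\wt\alpha\,\ov v(\theta_f)$ be the nearest point on that line, and \Return $\wt\alpha\,e(-\ip fa)$
\EndProcedure
\Procedure{Phase}{$h,\theta,a,\beta$}\Comment{The center is $\theta$}
\State For each $Q$-th root of unity $\omega$, let $\mathrm{val}(\omega)\gets\min_{u\in\mathcal U(\theta)}\|(\ov Y_{h,a+\beta}-\omega\ov Y_{h,a})u\|_2$
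\State \Return an $\omega$ with the smallest $\mathrm{val}(\omega)$
\EndProcedure
\end{algorithmic}
\end{algorithm}

Algorithm~\ref{alg:main} is the recovery algorithm. It uses a procedure \textsc{Decode}, given in Lemma~\ref{lem:decode}, which identifies a frequency from its bucket and some noisy phases. The constants $C_M,C_R,C_\eta$ are large and $\gamma_*$ is small. All hashings and shifts are independent of $x$, so the samples can be taken in advance.

\begin{algorithm}[ht]
\caption{Fourier sparse recovery with fitted filters}\label{alg:main}
\begin{algorithmic}[1]
\Procedure{HalveSparsity}{$x,y,k,\epsilon,\gamma$}\Comment{Lemma~\ref{lem:round}}
\State $M\gets\lceil k/(\epsilon\gamma)\rceil$, \ $R\gets\lceil C_R\log(2/(\epsilon\gamma))\rceil$, \ $L\gets\emptyset$
\State Draw a hashing of order $M$, the queries $\beta_j$ of \textsc{Decode}, and independent uniform $a_j\in G$
\For{each bucket $(h,\theta)$}
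\State Run \textsc{Decode} on the answers \Call{Phase}{$h,\theta,a_j,\beta_j$} and add its output, if any, to $L$
\EndFor
\For{$j=1\to R$}
\State Draw a fresh hashing of order $C_MM$ and a uniform $a\in G$
\State Compute \Call{Estimate}{$f,a$} for all $f\in L$
\EndFor
\State $\wt c_f\gets$ median of the $R$ estimates of $f$\Comment{Real and imaginary parts separately}
\State \Return the restriction of $\wt c$ to its $\min\{3k,|L|\}$ largest entries
\EndProcedure
\Procedure{SparseRecovery}{$x,k,\epsilon,\delta$}\Comment{Theorem~\ref{thm:formal}}
\State $y\gets0$, \ $\eta\gets\delta\,2^{-C_\eta\log^2n}$
\For{$i=0\to\lfloor\log_2k\rfloor$}
\State $k_i\gets\lfloor k/2^i\rfloor$, \ $\epsilon_i\gets\epsilon/(64(i+1)^2)$, \ $\gamma_i\gets\gamma_*/(i+1)^2$
\State $y\gets y+{}$\Call{HalveSparsity}{$x,y,k_i,\epsilon_i,\gamma_i$}
\EndFor
\State \Return $y$
\EndProcedure
\end{algorithmic}
\end{algorithm}

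If some hashing would have order above $n$, or if more than $n$ samples are planned, we instead compute the full FFT and return the $k$ largest coefficients.

\subsection{Analysis}\label{sec:analysis}

We begin with the only probabilistic property of the hashing that we use.

\begin{lemma}[collision bound]\label{lem:collision}
For $f\ne g$ we have $\E[\kappa(f,g)]=O(1/M)$. In fixed dimension we also have $\Pr[\|\theta_f-\theta_g\|\le\rho]\le3(3\rho)^m$ for every $\rho>0$.
\end{lemma}
\begin{proof}
Consider fixed dimension first. A tuple generates $G$ exactly when it spans $G/qG$ for every prime $q$. For a uniform tuple these events are independent, and each space has dimension at most $m-1$. So a uniform tuple generates $G$ with probability at least $\prod_q\prod_{j\ge2}(1-q^{-j})=\prod_{j\ge2}\zeta(j)^{-1}>1/3$.

Let $\ell$ be the order of $f-g$. For a uniform tuple, $\theta_f-\theta_g$ is uniform on $(\ell^{-1}\Z/\Z)^m$. For a generating tuple it is nonzero. This grid has no nonzero point of norm at most $\rho$ if $\rho\ell<1$, and it has at most $(3\rho\ell)^m$ such points otherwise. This proves the second claim.

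For prime side length, $(\ip{f-g}{b_j})_{j\le d}$ is uniform on the $p^d-1$ nonzero points of $(p^{-1}\Z/\Z)^d$. Let $j\ge1$. Since $B\le p$, the probability that $h(f)=h(g)$ and $\|\theta_f-\theta_g\|\le j/B$ is at most
\[
\frac{p^{d-r-1}(2jp/B+1)}{p^d-1}\le\frac{6j}{p^rB}.
\]
Thus in both settings this probability is $O(j^m/M)$, and $\E[\kappa(f,g)]\le\sum_{i\ge0}2^{-i}\,O((i+1)^{2m}/M)=O(1/M)$.
\end{proof}

The next fact is Ingham's construction \cite{ing34}. It appears only in the analysis.

\begin{fact}\label{fact:window}
There is a polynomial $F(\theta)=\sum_{s\in\Lambda_{2B}}F_s\,e(s\cdot\theta)$ with $F_s\ge0$, $F(0)=1$ and $|F|\le\phi$.
\end{fact}
\begin{proof}
Let $D_q(\theta)=q^{-1}\sum_{s=0}^{q-1}e(s\theta)$, so that $|D_q(\theta)|\le\min\{1,1/(2q\|\theta\|)\}$. Put
\[
F(\theta)=\prod_{i\le m}\prod_{j\ge1}D_{\lceil B/j^2\rceil}(\theta_i).
\]
All but finitely many factors equal $1$. The degree in each variable is less than $\sum_jB/j^2<2B$. Every factor with $j^2\le B\|\theta_i\|$ has modulus at most $1/2$.
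\end{proof}

Define the unit vectors $\psi(\theta)=(\sqrt{F_s}\,e(s\cdot\theta))_{s\in\Lambda_{2B}}$. They satisfy $\psi(\theta')^*\psi(\theta)=F(\theta-\theta')$.

\begin{definition}[free frequency]\label{def:free}
Let $S,L\subseteq G$ be fixed before a hashing of order $M$ is drawn.
\begin{itemize}
\item A frequency $g\in S$ is \emph{crowded} if $\sum_{g'\in S\setminus\{g\}}\kappa(g,g')>1/4$. Let $V_h$ be the span of $\psi(\theta_g)$ over the crowded $g$ of class $h$.
\item A frequency $f\in L$ is \emph{isolated} if $\sum_{g\in(S\cup L)\setminus\{f\}}\kappa(f,g)\le1/4$.
\item An isolated $f$ is \emph{blocked} if the projection of $\psi(\theta_f)$ onto $V_{h(f)}$ has squared norm above $1/2$. Otherwise it is \emph{free}.
\end{itemize}
\end{definition}

\begin{lemma}[existence of filters]\label{lem:filter}
The following hold.
\begin{enumerate}
\item Each $f\in L$ fails to be isolated with probability $O((|S|+|L|)/M)$.
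\item The expected number of blocked frequencies is $O(|S|^2/M)$.
\item If $f$ is free, there is a trigonometric polynomial $w$ with exponents in $\Lambda_A$ such that $w(\theta_f)=1$, $|w(\theta)|\le2\phi(\theta-\theta_f)$ for all $\theta$, and $w(\theta_g)=0$ for all $g\in S\setminus\{f\}$ of class $h(f)$.
\end{enumerate}
\end{lemma}
\begin{proof}
\textbf{Part 1.} Apply Lemma~\ref{lem:collision} and Markov's inequality. In the same way, the expected number of crowded frequencies is $O(|S|^2/M)$.

\textbf{Part 2.} Fix a class $h$, and let $\Psi$ have the columns $\psi(\theta_f)$ for the isolated $f$ of that class. The Gram matrix $\Psi^*\Psi$ has unit diagonal, and the absolute off-diagonal sum in each row is at most $1/4$. So $\|\Psi\|^2\le5/4$. If $P$ is the orthogonal projection onto $V_h$, then
\[
\sum_f\|P\psi(\theta_f)\|_2^2=\mathrm{tr}(P\Psi\Psi^*)\le\tfrac54\dim V_h .
\]
Summing over classes, the number of blocked frequencies is at most $5/2$ times the number of crowded ones.

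\textbf{Part 3.} Since $f$ is free, $\psi(\theta_f)$ is at distance at least $1/\sqrt2$ from $V_{h(f)}$. So there is $z_1\perp V_{h(f)}$ with $z_1^*\psi(\theta_f)=1$ and $\|z_1\|_2\le\sqrt2$.

Let $U$ be the set of uncrowded elements of $S\setminus\{f\}$ of class $h(f)$. In the Gram matrix of $\{\psi(\theta_g):g\in U\cup\{f\}\}$, the absolute off-diagonal sum is at most $1/4$ in row $f$, and at most $1/4+\kappa(g,f)\le1/2$ in row $g\in U$. Its smallest eigenvalue is therefore at least $1/2$. It follows that $\psi(\theta_f)$ is at distance at least $1/\sqrt2$ from the span of $\{\psi(\theta_g):g\in U\}$. So there is $z_2$ orthogonal to that span, with $z_2^*\psi(\theta_f)=1$ and $\|z_2\|_2\le\sqrt2$. Take
\[
w(\theta)=\big(z_1^*\psi(\theta)\big)\,\big(z_2^*\psi(\theta)\big)\,F(\theta-\theta_f).
\]
Each factor has exponents in $\Lambda_{2B}$ and equals $1$ at $\theta_f$. The first two are bounded by $\sqrt2$. The first vanishes at the crowded frequencies of the class, and the second vanishes on $U$.
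\end{proof}

Next we turn the filter into a short vector on which the measurement matrix acts like a single tone. Define the noise near $f$ by
\[
\nu_f=\sum_{g\notin S\cup\{f\}}|c_g|^2\kappa(f,g).
\]

\begin{lemma}[local witness]\label{lem:witness}
There is a constant $K\ge1$ with the following property. Fix a hashing, a free $f$, and a center $\theta$ with $\|\theta-\theta_f\|\le1/B$. Then there is $u_*\in\CC^{N(\theta)}$ with $\|u_*\|_2\le K$ and $\ov v(\theta_f)^\top u_*=1$, such that for all $a\in G$,
\[
\big\|\ov Y_{h(f),a}u_*-c_f\,e(\ip fa)\,\ov v(\theta_f)\big\|_2=O(\xi_f(a)+\eta\Xi).
\]
Here $\xi_f(a)\ge0$ satisfies $\E_a[\xi_f(a)^2]\le4\nu_f$ for uniform $a$.
\end{lemma}
\begin{proof}
Let $w$ be given by Lemma~\ref{lem:filter}, and let $u=(w(b))_{b\in\Gamma}$. The grid $\Gamma$ has spacing $1/(6B)$, so $\|u\|_2^2\le\sum_{i\ge0}4^{1-i}\,O((i+1)^{2m})=O(1)$. By \eqref{eq:v} we have $v(\theta_g)^\top u=w(\theta_g)$. So \eqref{eq:Y} gives
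\[
Y_{h(f),a}u=c_f\,e(\ip fa)v(\theta_f)+\sum_{g\notin S\cup\{f\},\ h(g)=h(f)}c_g\,e(\ip ga)\,w(\theta_g)\,v(\theta_g).
\]
Let $\xi_f(a)$ be the norm of the last sum. Distinct characters of $a$ are orthogonal and $\phi^2\le\phi$, so $\E_a[\xi_f(a)^2]\le4\nu_f$.

The vector $u$ has $O(n)$ entries, and those outside $N(\theta)$ have modulus at most $2^{2-\sqrt{\Delta-1}}$. By the choice of $\Delta$, their total norm is at most $\eta$. Hence $\lambda=\ov v(\theta_f)^\top\ov u$ satisfies $|\lambda-1|\le\eta\le1/2$. Put $u_*=\ov u/\lambda$. By \eqref{eq:pert}, truncating $u$ and replacing $Y$ by $\wt Y$ changes the product by $O(\eta\Xi)$. Restricting the rows does not increase the error. Dividing by $\lambda$ at most doubles it, and changes the main term by at most $2\eta|c_f|\le2\eta\Xi$.
\end{proof}

\begin{lemma}[reciprocity]\label{lem:recip}
Let $Z=Z^\top$. For all vectors $u,u_*,v$ and every $\alpha\in\CC$,
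\[
|\alpha|\cdot|v^\top u|\le\|u_*\|_2\,\|Zu\|_2+\|u\|_2\,\|Zu_*-\alpha v\|_2 .
\]
\end{lemma}
\begin{proof}
By symmetry, $\alpha\,v^\top u=u_*^\top Zu-u^\top(Zu_*-\alpha v)$. Now apply Cauchy--Schwarz.
\end{proof}

\begin{lemma}[guarantee of \textsc{Estimate} and \textsc{Phase}]\label{lem:prim}
The output of \textsc{Estimate} always has modulus $O(\Xi)$. There is a constant $C_1$ such that, for every free $f$ and all $a,\beta\in G$:
\begin{enumerate}
\item $|\textsc{Estimate}(f,a)-c_f|\le C_1(\xi_f(a)+\eta\Xi)$.
\item If $(h,\theta)$ is the bucket of $f$ and $|c_f|>C_1(\xi_f(a)+\xi_f(a+\beta)+\eta\Xi)$, then $\textsc{Phase}(h,\theta,a,\beta)$ is within $1/10$ of $e(\ip f\beta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $v=\ov v(\theta_f)$ and $\alpha=c_fe(\ip fa)$. If $\mathcal U(\theta_f)$ is nonempty, then $\|v\|_2\ge1/(2K)$, and so $|\wt\alpha|\le4K^2\|\ov Y_{h(f),a}\|=O(\Xi)$. In each part below, let $u_*$ be the witness of Lemma~\ref{lem:witness} for the center in use.

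\textbf{Part 1.} Let $E=\xi_f(a)+\eta\Xi$. Let $u,\wt\alpha$ be the values found by the procedure, and put $Z=\ov Y_{h(f),a}-\wt\alpha vv^\top$. The witness is admissible, so near-optimality of $u$ gives
\[
\|Zu\|_2=\|\ov Y_{h(f),a}u-\wt\alpha v\|_2=O(E).
\]
Lemma~\ref{lem:witness} also gives $\|Zu_*-(\alpha-\wt\alpha)v\|_2=O(E)$. Since $v^\top u=1$, Lemma~\ref{lem:recip} yields $|\alpha-\wt\alpha|=O(E)$.

\textbf{Part 2.} Let $E=\xi_f(a)+\xi_f(a+\beta)+\eta\Xi$ and $\omega_*=e(\ip f\beta)$. For $Z=\ov Y_{h,a+\beta}-\omega\ov Y_{h,a}$, Lemma~\ref{lem:witness} gives
\[
\|Zu_*-\alpha(\omega_*-\omega)v\|_2=O(E).
\]
By \eqref{eq:v} and the choice of $Q$, we have $\|\ov v(\theta)-v\|_2\le1/(4K)$. This has two consequences. First, $|\ov v(\theta)^\top u_*|\ge3/4$, so $u_*/(\ov v(\theta)^\top u_*)$ is admissible. Second, every admissible $u$ has $|v^\top u|\ge1/2$. The first gives an upper bound on $\mathrm{val}$, and the second with Lemma~\ref{lem:recip} gives a lower bound:
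\[
\frac{|c_f|\,|\omega-\omega_*|}{2K}-O(E)\le\mathrm{val}(\omega)\le\frac43|c_f|\,|\omega-\omega_*|+O(E).
\]
Some $Q$-th root of unity is within $\pi/Q$ of $\omega_*$. So the output is within $O(1/Q+E/|c_f|)$ of $\omega_*$, with a constant independent of $Q$. This is at most $1/10$ when $Q$ and $C_1$ are large.
\end{proof}

We now identify a frequency inside its bucket. Let $\gamma\in(0,1/2]$ and $\rho_0=(\gamma/n)^{1/m}/18$. In fixed dimension, call a hashing \emph{separated} if $\|\theta_g\|>2\rho_0$ for all $g\ne0$. By Lemma~\ref{lem:collision}, this fails with probability at most $3n(6\rho_0)^m\le\gamma$. For prime side length, call every hashing separated.

\begin{lemma}[guarantee of \textsc{Decode}]\label{lem:decode}
Fix a separated hashing of order $M$, and let $\ell=\log_2(2n/M)$. There is a procedure that draws $O(\ell+\log(1/\gamma))$ queries $\beta\in G$, from a distribution independent of $f$, with the following property. Suppose that, conditioned on the queries, the answers are independent and each is within $1/10$ of $e(\ip f\beta)$ with probability at least $0.99$. Then, given the bucket of $f$, the procedure outputs $f$ with probability at least $1-\gamma$. It runs in time $\poly(\log n,1/\gamma)$.
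\end{lemma}
\begin{proof}
Let $J=\lceil C\ell/\gamma\rceil$ for a large constant $C$.

\textbf{A test.} A test consists of a distribution on $\beta$ and $O(J)$ hypotheses, each of which predicts a unit complex number $\pi(\beta)$. Call a hypothesis \emph{right} if $|\pi(\beta)-e(\ip f\beta)|\le0.1$ always. Call it \emph{wrong} if $|\E_\beta[\pi(\beta)e(-\ip f\beta)]|\le1/2$. Each answer votes for all hypotheses whose prediction is within $0.2$ of it.

A right hypothesis gets a vote with probability at least $0.99$. For a wrong one, $\E|\pi(\beta)-e(\ip f\beta)|^2\ge1$. Its prediction is thus off by more than $0.3$ with probability at least $0.91/4>0.2$, and it gets a vote with probability at most $0.81$. Suppose a right hypothesis exists. By Hoeffding's inequality and a union bound, after $O(\log J)$ fresh queries the hypothesis with most votes is not wrong, except with probability $1/J$.

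\textbf{Refinement.} Suppose $\ip fb$ is known to lie in an arc of radius $\rho\le1/2$. Let $q=\lceil J/\rho\rceil$, and let $\beta=jb$ with $j$ uniform in $\{0,\dots,q-1\}$. The hypotheses are $O(J)$ points $\vartheta$ that cover the arc at spacing $1/(100q)$, with predictions $e(j\vartheta)$. The point nearest to $\ip fb$ is right. Every point at distance at least $1/q$ is wrong, by the bound on $D_q$ in the proof of Fact~\ref{fact:window}. So one test reduces the radius to $\rho/J$. The queries depend on $\rho$ but not on the center of the arc.

\textbf{Fixed dimension.} The bucket gives each coordinate of $\theta_f$ within $1/(2B)$. We refine each one to radius at most $\rho_0$. Since $1/(B\rho_0)\le18(n/(\gamma M))^{1/m}$, this takes $O(1+\ell/\log J)$ tests. By separation, $f$ is the only frequency consistent with the results. Finding it is an integer program in $d+m$ variables, namely the coordinates of $f$ and the integer parts of $\theta_f$. Integer programs with a fixed number of variables are solvable in polynomial time \cite{len83}.

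\textbf{Prime side length.} The bucket gives $\ip f{b_j}$ exactly for $j\le r$, and it gives $\ip f{b_{r+1}}$ within $1/(2B)$. If $p>J$, refine $\ip f{b_j}$ to radius below $1/(2p)$ for each $j>r$. This takes $O(1+\log(n/(p^rB))/\log J)$ tests.

If $p\le J$, split $b_{r+1},\dots,b_d$ into groups of $\lfloor\log_pJ\rfloor$ vectors, the last possibly smaller. For each group, take $\beta$ uniform in its span, and let the hypotheses be the at most $J$ characters of that span. One is right and all others are wrong. Since $(d-r)\log_2p\le\ell+\log_2J$, this takes $O(1+\ell/\log J)$ tests. In either case we then obtain $f$ by solving a linear system modulo $p$.

\textbf{Totals.} We make $O(1+\ell/\log J)=O(\ell)$ tests, so the failure probability is $O(\ell/J)\le\gamma$. The number of queries is $O(\ell+\log J)=O(\ell+\log(1/\gamma))$.
\end{proof}

The next lemma shows that one round halves the number of coordinates that remain to be found. Its last step is the usual argument for keeping the largest estimates; see \cite{glps10,pw11}.

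\begin{lemma}[guarantee of \textsc{HalveSparsity}]\label{lem:round}
Fix $x$ and $y$, and let $c=\wh x-y$. The output $z$ of $\textsc{HalveSparsity}(x,y,k,\epsilon,\gamma)$ is $3k$-sparse and satisfies $\|z\|_1=O(k\Xi)$. With probability $1-O(\gamma)$,
\[
\|(c-z)_{-\lfloor k/2\rfloor}\|_2^2\le(1+16\epsilon)\|c_{-k}\|_2^2+O(k\eta^2\Xi^2).
\]
The procedure takes $O\big(\frac k{\epsilon\gamma}\big(\log\frac{2n}k+\log\frac1{\epsilon\gamma}\big)\big)$ samples.
\end{lemma}
\begin{proof}
The bound on $\|z\|_1$ follows from Lemma~\ref{lem:prim}. Each shift costs $O(M)$ samples. We use two shifts per query of \textsc{Decode} and $R$ more for estimation, which gives the sample bound.

Let $S$ be the set of the $k$ largest coordinates of $c$, and put
\[
W=\|c_{-k}\|_2^2,\qquad\tau=\epsilon W/k+(4C_1\eta\Xi)^2 .
\]
We may assume $\Xi>0$. Under each hashing of the round, Lemma~\ref{lem:collision} gives $\E[\nu_f]=O(W/M)=O(\gamma\tau)$ for every $f$.

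\textbf{Location.} Call $f\in S$ \emph{large} if $|c_f|^2\ge\tau$. Apply Definition~\ref{def:free} with both sets equal to $S$. Suppose that the hashing is separated, that $f$ is large and free, and that $\nu_f\le\tau/(800(4C_1)^2)$. For any $\beta$, both $a$ and $a+\beta$ are uniform. By Markov's inequality, with probability at least $0.99$ both $\xi_f(a)$ and $\xi_f(a+\beta)$ are at most $\sqrt\tau/(4C_1)$. In that case Part 2 of Lemma~\ref{lem:prim} applies. So by Lemma~\ref{lem:decode}, $f$ enters $L$ with probability at least $1-\gamma$.

Separation and the bound on $\nu_f$ each fail with probability $O(\gamma)$. By Lemma~\ref{lem:filter}, the expected number of elements of $S$ that are not free is $O(k^2/M)=O(\gamma k)$. Hence the expected number of large frequencies outside $L$ is $O(\gamma k)$.

\textbf{Estimation.} Condition on $L$, which has size $O(M)$. Apply Definition~\ref{def:free} to $S$, $L$ and a hashing of order $C_MM$. Fix $f\in L$. If $C_M$ is large enough, then with probability at least $0.9$ two things hold: $f$ is isolated, and if $f$ is free then $\xi_f(a)\le\sqrt\tau/(4C_1)$.

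Let $\pi_f$ be the probability that $f$ is blocked. By Lemma~\ref{lem:prim}, one trial estimates $c_f$ within $\sqrt\tau/2$ with probability at least $0.9-\pi_f$. Lemma~\ref{lem:filter} gives $\sum_f\pi_f=O(\gamma k)$, so only $O(\gamma k)$ elements of $L$ have $\pi_f>0.1$. For all others, Hoeffding's inequality gives
\[
\Pr[|\wt c_f-c_f|>\sqrt\tau]\le e^{-\Omega(R)}\le\epsilon\gamma^2 .
\]
Thus the expected number of $f\in L$ with $|\wt c_f-c_f|>\sqrt\tau$ is $O(\gamma k)$.

\textbf{Selection.} Let $\mathcal B$ consist of these badly estimated frequencies and the large frequencies outside $L$. By Markov's inequality, $|\mathcal B|\le\lfloor k/2\rfloor$ with probability $1-O(\gamma)$. On this event we bound the energy of $c-z$ outside $\mathcal B$.

Let $T\subseteq L$ be the selected set. The coordinates in $T\setminus\mathcal B$ contribute at most $3k\tau$. The coordinates in $S\setminus T$ that are not large contribute at most $k\tau$. Those outside $S\cup T$ contribute at most $W$. If every large frequency lies in $T\cup\mathcal B$, the total is at most $W+4k\tau$.

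Otherwise, let $b$ be the largest $|c_f|$ over the large $f\notin T\cup\mathcal B$. These frequencies contribute at most $kb^2$. They lie in $L\setminus T$, so $|T|=3k$, and $T\setminus(S\cup\mathcal B)$ has at least $3k/2$ elements. Each such element $g$ was preferred to them, so $|c_g|\ge b-2\sqrt\tau$. These elements are counted in $W$ but do not lie outside $S\cup T$. The total is therefore at most
\[
W+4k\tau+k\big(b^2-\tfrac32(b-2\sqrt\tau)_+^2\big)\le W+16k\tau,
\]
because the bracket has its maximum $12\tau$ at $b=6\sqrt\tau$. Substituting $\tau$ finishes the proof.
\end{proof}

\begin{lemma}[running time]\label{lem:time}
Let $y$ be $k'$-sparse. For one hashing of order $M$ and one shift $a$, all entries of the matrices $\wt Y_{h,a}$ that occur in some $\ov Y_{h,a}$ can be computed in time $(k'+M)\poly(\log(n/\eta))$. Each call of \textsc{Estimate} or \textsc{Phase} then takes time $\poly(\log(n/\eta))$.
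\end{lemma}
\begin{proof}
The contribution of $\wh x$ to all the values $X_{h,a}(s)$ takes one FFT over $H$ for each $s$.

The contribution of $y$ is a nonequispaced FFT \cite{dr93} in each class, which can be done as follows. Write $\theta_g=b_g+o_g$ with $b_g\in\Gamma$ and $o_g\in[-\frac1{2A},\frac1{2A}]^m$. For $s\in\Lambda_{2A}$ we have $|s\cdot o_g|\le m$. So the Taylor polynomial of $e(s\cdot o_g)$ of degree $O(\log(1/\eta))$ has error at most $\eta$. Each of its $O(\log^m(1/\eta))$ monomials in $s$ takes one pass over $y$ and one FFT over $\Gamma$ per class.

We need the entries $(b,b+o)$ with $\|o\|\le2\Delta/B$, and there are $O(\Delta^m)$ such offsets $o\in\Gamma$. For a fixed offset,
\[
Y_{h,a}(b,b+o)=A^{-2m}\sum_{s\in\Lambda_{2A}}X_{h,a}(s)\Big(\sum_{s'\in\Lambda_A\cap(s-\Lambda_A)}e(-s'\cdot o)\Big)e(-s\cdot b).
\]
The inner sum is a product of $m$ geometric sums. Hence one FFT per class gives these entries for all $b$. The same formula holds for the computed values.

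Finally, each program minimizes the convex, $\|Z\|$-Lipschitz function $\|Zu\|_2$ over a Euclidean ball of radius at most $2K$ in an affine space of dimension $O(\Delta^m)$. The ellipsoid method reaches accuracy $\eta\|Z\|$ in $\poly(\Delta^m,\log(1/\eta))$ operations.
\end{proof}

\begin{theorem}[main result, formal version]\label{thm:formal}
Let $G=\Z_p^d$ with $p$ prime and $d$ arbitrary, or let $G=\Z_{p_1}\times\cdots\times\Z_{p_d}$ with $d$ fixed. Let $n=|G|$, $1\le k\le n$ and $\epsilon,\delta\in(0,1]$. For every $x\in\CC^G$, Algorithm~\ref{alg:main} reads
\[
O\big(\min\{n,\ (k/\epsilon)\log(2n/k)\}\big)
\]
samples, at positions whose distribution depends only on $G$, $k$ and $\epsilon$. It runs in expected time $(k/\epsilon)\poly(\log(n/\delta))$, and outputs a $6k$-sparse vector $y$ that satisfies \eqref{eq:goal} with probability at least $9/10$.
\end{theorem}
\begin{proof}
All hashings have order $O(k/\epsilon)$. If some order exceeds $n$, then $n=O(k/\epsilon)$, and the full FFT meets all the claims. Otherwise $1/\epsilon\le n/k$, and by Lemma~\ref{lem:round} the planned number of samples is
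\[
O\Big(\sum_{i\ge0}\frac{k(i+1)^4}{\epsilon\,2^i}\Big(\log\frac{2n}k+i\Big)\Big)=O\Big(\frac k\epsilon\log\frac{2n}k\Big).
\]
If this exceeds $n$, the full FFT again meets the claims.

In the remaining case, $y$ has at most $\sum_i3k_i\le6k$ nonzero coordinates throughout. There are $O(\log^2n)$ shifts in total, and $1/\gamma_i=O(\log^2n)$. So Lemmas~\ref{lem:decode} and~\ref{lem:time} give the running time. The expectation arises only from drawing the hashings by rejection sampling.

Let $y^{(i)}$ and $\Xi_i$ be the values of $y$ and $\Xi$ before round $i$, and let $W_i=\|(\wh x-y^{(i)})_{-k_i}\|_2^2$. Each round uses fresh randomness, and $k_{i+1}=\lfloor k_i/2\rfloor$. So with probability $1-O(\sum_i\gamma_i)\ge9/10$, every round satisfies
\[
W_{i+1}\le(1+16\epsilon_i)W_i+O(k_i\eta^2\Xi_i^2).
\]
We always have $\Xi_0\le\sqrt n\,\|\wh x\|_2$ and $\Xi_{i+1}=O(k\Xi_i)$, so $\Xi_i\le2^{O(\log^2n)}\|\wh x\|_2$. Also $\prod_i(1+16\epsilon_i)\le e^{0.42\epsilon}\le1+\epsilon$. After the last round the sparsity parameter is $0$, and therefore
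\[
\|\wh x-y\|_2^2\le(1+\epsilon)\|\wh x_{-k}\|_2^2+\eta^2\,2^{O(\log^2n)}\|\wh x\|_2^2 .
\]
For large enough $C_\eta$ this is \eqref{eq:goal}.
\end{proof}

\section{Matching Lower Bound}

We use the Gaussian channel argument of Price and Woodruff \cite{pw11}. Their theorem for general linear sketches is stated for $k\log n=o(n)$. We give the argument for Fourier samples so as to cover $k$ up to a constant fraction of $n$.

\begin{theorem}[lower bound]\label{thm:lower}
There is a constant $c_0>0$ such that the following holds for every finite abelian group of order $n$, every $k\le c_0n$, every $\epsilon\in(0,1]$ and every $\delta\le\epsilon/100$. Suppose a nonadaptive algorithm outputs, for every signal, a $6k$-sparse vector satisfying \eqref{eq:goal} with probability at least $9/10$. Then it reads $\Omega(\min\{n,(k/\epsilon)\log(n/k)\})$ samples.
\end{theorem}
\begin{proof}
Increasing $\epsilon$ only weakens the guarantee, so we may assume $\epsilon\ge(k/n)\ln(n/k)$. A greedy choice gives a family of $e^{\Omega(k\log(n/k))}$ subsets of $G$ of size $k$, any two of which share at most $k/2$ elements. Draw $S$ uniformly from this family, and draw uniform signs $s\in\{\pm1\}^G$. Let $g$ have independent centered complex Gaussian entries of variance $V/n$, where $V=k/(C\epsilon)$ and $C$ is a large constant. Set $\wh x=s\mathbf 1_S+g$.

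With probability at least $9/10$, we have $\|g\|_2^2\le20V$, and the $7k$ largest entries of $g$ have total energy $O(k(V/n)\log(n/k))=O(k/C)$. Suppose also that the algorithm succeeds. Then the $7k$-sparse vector $D=s\mathbf 1_S-y$ satisfies
\[
\|D+g\|_2^2\le(1+\epsilon)\|g\|_2^2+2\delta^2(k+\|g\|_2^2).
\]
Expanding the left side gives
\[
\|D\|_2^2\le O(\sqrt{k/C})\,\|D\|_2+O(k/C)+k/5000 .
\]
For large $C$ this forces $\|D\|_2<\sqrt k/2$. For distinct $S$ in the family, the vectors $s\mathbf 1_S$ are at distance at least $\sqrt k$. So $y$ and $s$ determine $S$ with probability at least $4/5$. By Fano's inequality, the samples carry $\Omega(k\log(n/k))$ information about $S$, given $s$ and the coins of the algorithm.

On the other hand, the noise values at distinct time points are independent complex Gaussians of variance $V$. The sample positions are independent of $s$, so the noiseless value at each position has second moment $k$. By the capacity of the Gaussian channel and Jensen's inequality, $q$ samples carry at most $q\ln(1+k/V)\le C\epsilon q$ information about $S$. Hence $q=\Omega((k/\epsilon)\log(n/k))$.
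\end{proof}

\end{document}
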